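\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Ntop}{N^{\mathrm{top}}}
\newcommand{\Etop}{E^{\mathrm{top}}}
\newcommand{\Loss}{\mathrm{Loss}}
\newcommand{\Floor}{\mathrm{Floor}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\Sur}{\mathrm{Sur}}
\newcommand{\opt}{\mathrm{opt}}

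\title{Optimal Matroid Prophet Inequalities from Constantly Many Samples,\\
against an Almighty Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $\varepsilon>0$, we give a $(1/2-\varepsilon)$-competitive prophet
inequality for arbitrary matroids in which the number of samples per
distribution depends only on $\varepsilon$. It holds against an almighty
adversary, who orders the arrivals after seeing the samples, the values, and
all coins of the algorithm. The constant $1/2$ is the best possible even for
known distributions in rank one. Against this adversary, the previous
sample-based guarantees were $1/4-\varepsilon$ from polylogarithmically many
samples and $2^{-293}$ from one sample.

The algorithm learns prices by a random walk on chains of flats. The price of
an element rises when a fresh sample spans it and falls otherwise, so each
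element is available about half of the time. This alone gives the ratio
$1/2-\varepsilon$ from $O_\varepsilon(\log r)$ samples in rank $r$. To remove
the dependence on the rank, we show that constantly many samples suffice to
collect, in every order, almost all the weight of the arrivals that samples of
comparable or larger weight do not span.
\end{abstract}

\section{Introduction}

In a matroid prophet inequality, each of the $n$ elements of a known matroid
has an independent nonnegative random value. The values are revealed one by
one, and the algorithm decides on the spot whether to keep each element,
subject to keeping an independent set. Its \emph{competitive ratio} compares
its expected value with the expected maximum weight of an independent set.
Two features determine how hard this is: what the algorithm knows about the
distributions, and what the adversary knows when it chooses the order.

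In rank one, neither feature matters. The best ratio is $1/2$ for known
distributions and a known order. Rubinstein, Wang, and Weinberg~\cite{rww}
obtain the same ratio from one sample per distribution, and their rule
tolerates an \emph{almighty} adversary, who sees all samples, values, and
coins in advance. For general matroids, Kleinberg and Weinberg~\cite{kw} proved
the ratio $1/2$ for known distributions. Abdi, Banihashem, Hajiaghayi, and
Mittal recently strengthened this in each direction separately. One sample
suffices if the order is independent of all the randomness~\cite{abhm}, and an
almighty adversary can be tolerated if the distributions are
known~\cite{abhm-almighty}. This leaves the following question.

\begin{question}\label{q:main}
Can the optimal matroid prophet inequality be approached against an almighty
adversary with a number of samples that does not depend on the matroid?
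\end{question}

The known guarantees in this model were far from an answer. Fu et
al.~\cite{fu} and Feldman, Svensson, and Zenklusen~\cite{fsz26} obtain
$1/4-\varepsilon$ from polylogarithmically many samples. They use online
contention resolution, which requires $\Omega(\log r)$ samples in rank $r$.
An OpenAI preprint~\cite{openai} obtains a constant ratio from one sample,
stated as $2^{-310}$ and proved as $2^{-293}$. We answer
Question~\ref{q:main} affirmatively.

The difficulty comes from valuable arrivals that no sample reveals. Suppose
that an edge $uv$ of a graph is enormously valuable with tiny probability,
and that many paths of cheap edges join $u$ to $v$. The adversary presents a
complete path first. The algorithm has to refuse part of that path without
knowing that $uv$ is special. It can reserve the flat of endangered elements,
but the elements inside that flat may endanger each other in turn. This can
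recur at an unbounded number of weight scales, so we cannot spend a fresh
sample, or a fixed error probability, on each of them. Moreover, rank one
already consumes the entire factor of two, so this protection must be almost
free.

\subsection{Our results}

Our algorithms fix all their rules before the first arrival. They compute a
\emph{plan}, which consists of a matroid $N$ whose independent sets are
independent in the given matroid, and a set $\Omega$ of element--value pairs.
An arrival is accepted if it lies in $\Omega$ and preserves independence in
$N$. We write $\val(X)$ for the value collected from the value vector $X$ in
the order that is worst for this plan and this $X$.
Table~\ref{tab:results} compares the guarantees.

\begin{table}[htbp]
\centering
\begin{tabular}{llll}
\toprule
Samples per distribution & Order & Ratio & Source\\
\midrule
distributions known & almighty & $1/2$ & \cite{abhm-almighty}\\
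$1$ & fixed & $1/2$ & \cite{abhm}\\
$O_\varepsilon(\log n+\log r\,\log^2\log r)$ & almighty & $1/4-\varepsilon$ & \cite{fsz26}\\
$1$ & almighty & $2^{-293}$ & \cite{openai}\\
\midrule
$O_\varepsilon(1)$ & almighty & $1/2-\varepsilon$ & Theorem~\ref{thm:main}\\
$O(\varepsilon^{-6}\log(r/\varepsilon))$ & almighty & $1/2-\varepsilon$ & Theorem~\ref{thm:log}\\
\bottomrule
\end{tabular}
\caption{Prophet inequalities for arbitrary matroids. No ratio above $1/2$
is possible in any row.}
\label{tab:results}
\end{table}

\begin{theorem}[Constantly many samples]\label{thm:main}
For every $\varepsilon\in(0,1/2)$ there is
$k=\exp(O(\varepsilon^{-6}\log(1/\varepsilon)))$ with the following property.
Let $M$ be any matroid, and let $(X_e)_{e\in E}$ be independent nonnegative
values with $\E\OPT(X)<\infty$. From $M$ and $k$ independent samples of each
$X_e$, a randomized algorithm computes a plan with
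\[
 \E\val(X)\ge\Bigl(\frac12-\varepsilon\Bigr)\E\OPT(X).
\]
\end{theorem}

The minimum over orders is inside the expectation, so the bound holds against
an almighty adversary. For fixed $\varepsilon$ and an independence oracle, the
running time is polynomial in $n$ and the bit length of the observed values.
The first part of the proof already gives a polynomial dependence on
$\varepsilon$, at the cost of a logarithm of the rank.

\begin{theorem}[Polynomial dependence on $\varepsilon$]\label{thm:log}
For matroids of rank $r\ge1$, the conclusion of Theorem~\ref{thm:main} also
holds with $k=O(\varepsilon^{-6}\log(r/\varepsilon))$.
\end{theorem}

Both theorems apply to delegation in the sense
of~\cite{bd,abhm-almighty}. If a plan is offered as a menu to an agent with
positive additive utilities, every best response is a maximal acceptable set,
and is therefore worth at least $\val(X)$ to the principal. Hence the optimal
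factor of~\cite{abhm-almighty} can be approached from $O_\varepsilon(1)$
samples, however the agent's utilities are correlated with $X$.

We do not determine whether a single sample gives exactly $1/2$ against an
almighty adversary, or whether $\mathrm{poly}(1/\varepsilon)$ samples suffice
in Theorem~\ref{thm:main}. Unlike the algorithm of~\cite{abhm}, ours uses
numerical values.

\subsection{Techniques}

\emph{A walk on prices.}
The median rule of Samuel-Cahn~\cite{sc} posts a price at which the single
slot is sold with probability $1/2$. We find a matroid analogue by trial and
error. The state is a chain of flats with a price for each minor. On a fresh
sample, an element moves one step up a geometric ladder of prices if the
affordable sample elements span it in its minor. Otherwise it moves one step
down. The result is again a chain of flats. A walk on a short ladder goes up
and down almost equally often, so each element is unspanned about half of the
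time. This counting holds for all elements at once, including those whose
large values were never sampled. The same counting for ranks shows that about
half of the capacity is sold.

\emph{Protecting what lies above the ladder.}
With $O_\varepsilon(1)$ steps, the ladder must have bounded length. We
therefore split the matroid into minors, each with its own short ladder. An
arrival whose value is above its ladder is then rarely spanned by samples of
comparable or larger weight. It can still be spanned by much lighter arrivals,
and we must save almost all of this weight. We peel the possible arrivals into
layers, reusing one set of samples. Although the number of layers is
unbounded, the fate of any one arrival is uncertain in only a few of them in
expectation. Randomly shifted blocks of consecutive layers therefore confine
the problem to bounded depth.

\emph{Intersecting independent spans.}
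To separate two blocks we need a flat that contains the deeper block, and
whose contraction does little harm to the shallower one. For the span of one
sample, we can only show that a given arrival is unharmed with some constant
probability. We use the \emph{intersection} of the spans of many independent
samples. It still contains nearly all of the deeper block, and it is harmless
as soon as one of the spans is.

\subsection{Related work}\label{sec:related}

Azar, Kleinberg, and Weinberg~\cite{akw} initiated the study of prophet
inequalities from samples. For a single choice, Cristi and
Ziliotto~\cite{cz} showed that $O_\varepsilon(1)$ samples approach the optimal
ratios in random order and in free order. For matroids, a constant ratio from
constantly many samples implies the matroid secretary
conjecture~\cite{fu,abhm}. That conjecture and its strong form were settled
in~\cite{singla,abhm,huang}; see also the merged paper~\cite{merged}. The
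distributional invariants used there need an order that is independent of the
samples.

Greedy selection in a chain of minors appears in~\cite{fsz15,fsz16}. For
known distributions, chains with one price per minor are used by
Kalantarzadeh and Pashkovich~\cite{kp} and by Abdi et
al.~\cite{abhm-almighty}. We follow the latter in bounding the worst basis by
its price plus the surplus of its forced elements.

Sections~\ref{sec:stable} and~\ref{sec:sparse} owe several ideas
to~\cite{openai}. These are the density expansions and their generator budget,
the counting of pivot patterns, the construction of flats from light classes
to heavy ones, and the exposure argument showing that an element seldom leaves
at an unlikely step. We prove the versions that we need. That work loses
constant factors by discarding alternate layers, thinning the arrivals, and
running a separate single-choice branch. The new ingredients here are the
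price walk, the almost lossless construction of Section~\ref{sec:sparse} based
on intersected spans, and their combination.

\emph{Organization.}
Section~\ref{sec:prelim} sets up plans and normalizes the instance.
Section~\ref{sec:walk} analyzes the price walk and proves
Theorem~\ref{thm:log}. Section~\ref{sec:stable} constructs flats that are
stable under small contractions. Section~\ref{sec:sparse} handles the arrivals
above the ladders, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Let $M$ be a matroid on $E$ with rank function $r$ and closure $\cl$, and put
$r(Z\mid Q)=r(Z\cup Q)-r(Q)$. We delete the loops of $M$ at the outset.
Logarithms are natural, and $O(\cdot)$ hides only absolute constants.

An \emph{item} is a pair $(e,w)$ with $e\in E$ and weight $w>0$. Inside $r$ or
$\cl$, a set of items stands for its set of elements. A \emph{draw} is a random
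set of items with at most one item per element, independently across
elements. An \emph{instance} is the law of a draw, and its \emph{mass} $W$ is
the expected total weight of a draw. Value vectors and sample vectors are
draws once their zero entries are omitted. The letter $X$ always denotes a
draw independent of everything used to compute the plan.

A chain of flats $E=C_0\supseteq\cdots\supseteq C_q=\varnothing$ defines a
\emph{chain matroid}, the direct sum of the \emph{parts} $(M|C_{i-1})/C_i$.
Its independent sets are independent in $M$. Suppose that each part has a
nonnegative price, nondecreasing in $i$, and that each element has the price of
its part. An independent set $I$ of $M$ satisfies $|I\cap C_i|\le r(C_i)$, so
summation by parts gives
\begin{equation}\label{eq:dual}
 \text{total price of }I\ \le\ \sum_{\text{parts}}
 (\text{price of the part})\cdot(\text{rank of the part}).
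\end{equation}

In every order, a plan $(N,\Omega)$ outputs a basis of $X\cap\Omega$ in $N$,
and $\val(X)$ is the least weight of such a basis. An item of $X$ is
\emph{forced} if it lies in $\Omega$ and the other items of $X\cap\Omega$ do not
span it in $N$. Forced items belong to every such basis.

Besides Hoeffding's inequality, we use three standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:harris} An increasing and a decreasing event of independent bits
are nonpositively correlated~\cite{harris}.
\item\label{f:sign} For affine functions $f_1,\ldots,f_\nu$ on $\mathbb R^d$,
there are at most $\sum_{j\le d}\binom\nu j$ sets of the form
$\{i:f_i(y)>0\}$~\cite{wd,sauer}. Also
$\sum_{j\le\alpha\nu}\binom\nu j\le(\mathrm e/\alpha)^{\alpha\nu}$ for
$0<\alpha\le1$.
\item\label{f:massart} For independent fair signs $s_1,\ldots,s_\nu$ and a
nonempty family $\mathcal S$ of subsets of $[\nu]$, we have
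$\E\max_{S\in\mathcal S}\sum_{i\in S}s_i\le\sqrt{2\nu\log|\mathcal S|}$~\cite{massart}.
\end{enumerate}

It is enough to prove the ratio $1/2-O(\varepsilon)$ when
$1/\varepsilon\ge2$ is an integer. Put $\delta=\varepsilon^3$. An instance is
\emph{normalized} if its mass is finite, all weights exceed a known $w_0>0$,
and each element has an item with probability at most $1-\delta$. The next
lemma lets us measure errors against $W$. Its filter is a sparser version of
the one in~\cite[Section~6.1]{abhm}.

\begin{lemma}[Normalization]\label{lem:normalize}
Suppose that, for every normalized instance, $k$ draws suffice to compute a
plan with
\begin{equation}\label{eq:goal}
 \E\val(X)\ge\tfrac12\E\OPT(X)-O(\delta)W.
\end{equation}
Then $k+1+1/\varepsilon$ samples give the ratio $1/2-O(\varepsilon)$ on every
instance.
\end{lemma}

\begin{proof}
Write $\opt=\E\OPT(X)$ for the original instance. Let $\mu$ be the largest
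value in $1/\varepsilon$ sample vectors, so $\E\mu\le\opt/\varepsilon$. If
$\mu=0$, use $M$ and allow all items. With $q=\Pr(X\ne\varnothing)$, each item
is alone with probability at least $1-q$, so this earns at least
$(1-q)\opt$. The shortfall from $\opt$ in this case contributes at most
$q(1-q)^{1/\varepsilon}\opt\le\varepsilon\opt$.

If $\mu>0$, we discard items from $X$ and from all later samples in three
ways. First, discard weights at most $w_0=\varepsilon^2\mu/n$. This costs at
most $n\E w_0\le\varepsilon\opt$. Second, discard each item independently with
probability $\delta$. For $X$, these coins are tossed in advance, one per
element, and become part of $\Omega$.

Third, order items by decreasing weight, breaking ties by a fixed order of
$E$. Let $S$ keep each item of one new sample with probability
$\varepsilon^2$. Discard $(e,w)$ if the items of $S$ on other elements that
precede it span $e$. Let $y=y_e(w)$ be the probability of passing this test,
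and let $z=z_e(w)$ be the same probability with a full draw in place of $S$.
By the greedy algorithm,
\[
 \sum_e\E[X_ez_e(X_e)]=\opt,\qquad
 \sum_e\E[X_ey_e(X_e)]=\varepsilon^{-2}\E\OPT(S)\le\varepsilon^{-2}\opt.
\]
An element has a preceding item in a full draw at least as often as in the
union of $\varepsilon^{-2}$ copies of $S$, so $z\le y^{1/\varepsilon^2}$.
Separating the cases $y\ge1-\varepsilon$ and $y<1-\varepsilon$ gives
$z(1-y)\le\varepsilon z+O(\varepsilon^3)y$. The test therefore removes expected
weight $O(\varepsilon)\opt$ from the greedy basis.

Given $\mu$ and $S$, the remaining items form a normalized instance. Its
mass, averaged over $S$, is at most $\varepsilon^{-2}\opt$. Now
apply~\eqref{eq:goal}.
\end{proof}

From now on all instances are normalized. Discarding a fixed set of items
preserves this property.

\section{A tight guarantee from a walk on prices}\label{sec:walk}

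We describe the walk in Section~\ref{sec:walk-alg} and analyze it in
Section~\ref{sec:walk-analysis}. Section~\ref{sec:walk-log} deduces
Theorem~\ref{thm:log}.

\subsection{The algorithm}\label{sec:walk-alg}

The input is a chain of flats
$E=P_0\supseteq P_1\supseteq\cdots\supseteq P_{q+1}=\varnothing$ and scales
$\tau_i=\tau_0\rho^i$, where $\tau_0>0$ and $\rho>1$. Let
$N_i=(M|P_i)/P_{i+1}$. An item $(e,w)$ with $e$ in $N_i$ is \emph{high} if
$i=0$ or $w>\tau_i$. Put
\[
 L=\lceil\delta^{-1}\log\rho\rceil,\qquad T=L/\delta,\qquad
 \lambda=\rho^{1/L}\le\mathrm e^\delta,\qquad
 \pi(i,\ell)=\tau_{i-1}\lambda^\ell\quad(i\ge1).
\]
Thus the ladder of $N_i$ runs from $\pi(i,0)=\tau_{i-1}$ to
$\pi(i,L)=\tau_i$.

At time $t$, every $e\in P_1$ has a \emph{level}
$\ell_t(e)\in\{0,\ldots,L\}$. If $e$ is in $N_i$, its price is
$\pi_t(e)=\pi(i,\ell_t(e))$. An item $(e,w)$ is \emph{affordable} if
$w\ge\pi_t(e)$. Define
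\[
 H_t(i,\ell)=P_{i+1}\cup\{e\in P_i\setminus P_{i+1}:\ell_t(e)\ge\ell\}.
\]
We check below that these sets are flats. Together with $E$ they form a chain,
whose chain matroid we call $M_t$. Its parts are $N_0$ and, for each
$(i,\ell)$, a part on the elements of $N_i$ at level $\ell$.

\begin{algorithm}[htbp]
\caption{The price walk}\label{alg:walk}
\DontPrintSemicolon
Set $\ell_0(e)\gets0$ for all $e\in P_1$\;
\For{$t=0,\ldots,T-1$}{
 Take a fresh draw $S_t$\;
 \ForEach{$e\in P_1$}{
  \uIf{$\ell_t(e)=0$, or $\ell_t(e)<L$ and the affordable items of $S_t$ span $e$ in $M_t$}
   {$e$ \emph{rises}: $\ell_{t+1}(e)\gets\ell_t(e)+1$\;}
  \lElse{$e$ \emph{falls}: $\ell_{t+1}(e)\gets\ell_t(e)-1$}
 }
}
Choose $t$ uniformly from $\{0,\ldots,T-1\}$\;
Let $\Ntop$ be the direct sum of $N_0$ and the parts of $M_t$ at level $L$, with ground set $\Etop$\;
\Return{the plan that allows the affordable items in the parts of $M_t$ at levels $1,\ldots,L-1$, allows nothing at level $0$, and follows a separate \emph{top plan} for $\Ntop$ on $\Etop$}
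\end{algorithm}

All levels at time $t$ have the parity of $t$. For $\ell\equiv t\pmod2$, it
follows that
\begin{equation}\label{eq:interlace}
 H_{t+1}(i,\ell)=H_{t+1}(i,\ell+1)
 =H_t(i,\ell+1)\cup\{\text{elements rising from part }(i,\ell)\}.
\end{equation}
This set is $P_i$ if $\ell=0$ and $P_{i+1}$ if $\ell\ge L$. Otherwise it is the
closure of $H_t(i,\ell+1)$ together with the affordable items of $S_t$ in the
part. By induction, all the sets are flats. Note also that $\Ntop$ is a
restriction of $\bigoplus_iN_i$.

\begin{proposition}[Price walk]\label{prop:walk}
Let $\Floor=\sum_{i\ge1}\tau_{i-1}r(N_i)$. Let $\Loss$ be the expected weight of
the high items of $X$ on $\Etop$ that are not forced in the top plan. Then
\[
 \E\val(X)\ge\tfrac12\E\OPT(X)-O(\delta)W-\Floor-\Loss.
\]
\end{proposition}

\subsection{Analysis of the walk}\label{sec:walk-analysis}

\begin{proof}[Proof of Proposition~\ref{prop:walk}]
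For $\ell\equiv t\pmod2$, split the rank of part $(i,\ell)$ into the amounts
that go up and down:
\[
 u_t(i,\ell)=r(H_{t+1}(i,\ell+1))-r(H_t(i,\ell+1)),\qquad
 d_t(i,\ell)=r(H_t(i,\ell))-r(H_{t+1}(i,\ell)).
\]
Both are zero for the other parity, and $d_t(i,0)=u_t(i,L)=0$. Define the
revenue and the surplus by
\begin{align*}
 \Rev&=\frac1T\,\E\sum_{t,i}\ \sum_{0<\ell<L}\pi(i,\ell)\,u_t(i,\ell),\\
 \Sur&=\frac1T\,\E\sum_t\sum_{\substack{(e,w)\in X\\ e\in P_1}}
 (w-\pi_t(e))_+\,\ind\{e\text{ falls at time }t\}
 +\E\sum_{\substack{(e,w)\in X\\ e\notin P_1}}w.
\end{align*}

\emph{The value of the plan.}
Condition on the state at time $t$, and consider a part with $0<\ell<L$. Every
basis of its affordable items in $X$ weighs at least $\pi(i,\ell)$ times their
rank, plus $w-\pi(i,\ell)$ for each forced item $(e,w)$. The rank has the law of
$u_t(i,\ell)$. An affordable item on $e$ is forced with at least the
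probability that $e$ falls, because the rest of $X$ is distributed as $S_t$
with its item on $e$ removed. At level $L$, only high items have positive
surplus, and the top plan collects all high weight except $\Loss$. Hence
\begin{equation}\label{eq:lower}
 \E\val(X)\ge\Rev+\Sur-\Loss.
\end{equation}

\emph{The optimum.}
Give each $e\in P_1$ the price $\lambda\pi_t(e)$, one step above its own, and
give $N_0$ the price zero. These prices are nondecreasing along the chain,
since $\pi(i,L)=\pi(i+1,0)$. By~\eqref{eq:dual}, for every $t$,
\begin{equation}\label{eq:upper}
 \OPT(X)\le\sum_{i,\ell}\pi(i,\ell+1)\bigl(u_t(i,\ell)+d_t(i,\ell)\bigr)
 +\sum_{\substack{(e,w)\in X\\ e\in P_1}}(w-\lambda\pi_t(e))_+
 +\sum_{\substack{(e,w)\in X\\ e\notin P_1}}w.
\end{equation}
The quantity $r(H_t(i,\ell+1))-r(P_{i+1})$ starts at zero, stays nonnegative,
and changes at step $t$ by $u_t(i,\ell)-d_t(i,\ell+1)$. Thus
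$\sum_td_t(i,\ell+1)\le\sum_tu_t(i,\ell)$. The first sum
in~\eqref{eq:upper} therefore has expected time average at most
$2\lambda^2(\Rev+\Floor)$, where $\Floor$ covers the terms $u_t(i,0)$.

Next fix an item $(e,w)$ with $e\in P_1$. For each $\ell<L$, the rises of $e$
from $\ell$ outnumber its falls from $\ell+1$ by at most one. Matching these
rises and falls gives
\[
 \sum_t(w-\lambda\pi_t(e))_+\le
 2\sum_{t:\ e\text{ falls}}(w-\pi_t(e))_++Lw.
\]
Averaging~\eqref{eq:upper} now yields
$\E\OPT(X)\le2\lambda^2(\Rev+\Floor+\Sur)+\delta W$. Since
$\lambda\le\mathrm e^\delta$ and $\E\OPT(X)\le W$, the claim follows
from~\eqref{eq:lower}.
\end{proof}

\subsection{A single ladder}\label{sec:walk-log}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Let $\tau_1$ be the largest weight in $1/\delta$ draws, so
$\E\tau_1\le W/\delta$. Run Algorithm~\ref{alg:walk} with $P_1=E$,
$P_2=\varnothing$, and $\rho=r(E)/\delta^2$. Then
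$\E\Floor=\delta^2\E\tau_1\le\delta W$. The top plan uses $\Ntop$ and allows all
high items. If the $1/\delta$ draws are all empty, put $\tau_1=0$ and take
$P_1=\varnothing$ instead, so that all items are high and no walk is needed.

A high item is forced unless another item of $X$ is heavier than $\tau_1$. By
symmetry among the draws, this has probability at most $\delta$. Hence
$\E\Loss\le\delta W$, and~\eqref{eq:goal} holds with
$T+1/\delta=O(\delta^{-2}\log(r/\delta))$ draws. Apply
Lemma~\ref{lem:normalize}.
\end{proof}

\section{Flats that are stable under small contractions}\label{sec:stable}

This section enlarges a chain of flats so that contracting a small set moves
few items into any flat of the chain. The bounds do not depend on the length of
the chain. We use the construction twice, with different integer parameters
$\Lambda,\theta,\kappa\ge2$.

\subsection{Weight classes and expansions}\label{sec:classes}

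Put $\rho=\Lambda^{1/\delta}$. Choose $u$ uniformly from
$\{0,\ldots,1/\delta-1\}$, and let $\tau_h=w_0\Lambda^{-u}\rho^h$ for $h\ge0$.
\emph{Class} $h\ge1$ consists of the items with weight in
$(\Lambda\tau_{h-1},\tau_h]$. Items in no class are discarded. This happens to
each item with probability $\delta$, so it costs expected mass $\delta W$. We
now fix $u$.

When only the class of an item matters, we write the item as $(e,h)$. Let
$x_{e,h}$ be its probability in a draw. Put $x_h(C)=\sum_{e\in C}x_{e,h}$ and
$n_h=x_h(E)$, and write $n_{>h}$ and $n_{\ge h}$ for the corresponding sums
over classes. Since $\sum_{h<h'}\tau_h\le2\tau_{h'-1}$,
\begin{equation}\label{eq:classes}
 \sum_{h\ge1}\tau_hn_h\le\rho W,\qquad
 \sum_{h\ge0}\tau_hn_{>h}\le\frac{2W}\Lambda.
\end{equation}

Take $\kappa\theta$ draws, and keep each of their items independently with
probability $1/4$. Call the result $D$. Let $D_h$ be the multiset of elements
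of its class-$h$ items, so $\E|D_h|=\kappa\theta n_h/4$. Following~\cite{openai},
the \emph{expansion} $\ex_h(F)$ of $F\subseteq E$ is the largest maximizer of
\[
 \varphi(Q)=|D_h\cap Q|-\kappa\,r(Q)\qquad\text{over }Q\supseteq F,
\]
where elements are counted with multiplicity. The next lemma is
from~\cite{openai}; we include its short proof.

\begin{lemma}\label{lem:expansion}
The set $\ex_h(F)$ is a well-defined flat, increases with $F$, and is contained
in $\cl(F\cup D_h)$. Moreover:
\begin{enumerate}[label=(\alph*)]
\item If $Q=\ex_h(F)$, then $|D_h\cap(\cl(Q\cup Y)\setminus Q)|\le\kappa|Y|$ for
every $Y\subseteq E$.
\item Let $F_1\supseteq\cdots\supseteq F_h$, $Q_i=\ex_h(F_i)$, and
$Q_{h+1}=\varnothing$. There are \emph{generators} $\Sigma_i\subseteq D_h$ with
$Q_i=\cl(F_i\cup Q_{i+1}\cup\Sigma_i)$ and $\sum_i|\Sigma_i|\le|D_h|/\kappa$.
In particular, $Q_i\subseteq\cl(F_i\cup\bigcup_j\Sigma_j)$.
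\end{enumerate}
\end{lemma}

\begin{proof}
Since $\varphi$ is supermodular, its maximizers are closed under union. Taking
the closure does not decrease $\varphi$, so the largest maximizer is a flat.
Let $Q,Q'$ be the expansions of $F\subseteq F'$. Then
$\varphi(Q\cap Q')\le\varphi(Q)$, so $\varphi(Q\cup Q')\ge\varphi(Q')$, and
hence $Q\subseteq Q'$. The set $F\cup(D_h\cap Q)$ spans $Q$, since otherwise it
would have a larger value of $\varphi$.

Part (a) follows by comparing $Q$ with $\cl(Q\cup Y)$. For (b), choose
$\Sigma_i\subseteq D_h$ as a basis of $Q_i$ over $F_i\cup Q_{i+1}$. Comparing
$Q_i$ with $F_i\cup Q_{i+1}$ gives
$\kappa|\Sigma_i|\le|D_h\cap(Q_i\setminus Q_{i+1})|$. Sum over $i$.
\end{proof}

\subsection{From the sample to the distribution}

Lemma~\ref{lem:expansion}(a) concerns the sample $D_h$. We transfer it to the
probabilities $x_{e,h}$, for a whole chain at once. As in~\cite{openai}, the
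point is to count patterns without paying for the length of the chain. We do
so by writing them as sign patterns.

\begin{lemma}[Stability]\label{lem:stable}
Let $F_1\supseteq\cdots\supseteq F_h$ be determined by the classes of $D$ below
$h$ and by randomness independent of $D$. Put $Q_i=\ex_h(F_i)$ and
$C(Z)=\bigcup_i(\cl(Q_i\cup Z)\setminus Q_i)$. For every random set
$Z\subseteq E$, which may depend on $D$,
\[
 \E\,x_h(C(Z))\le\frac{8\,\E|Z|}\theta+O(\kappa^{-1/3})\,n_h.
\]
\end{lemma}

\begin{proof}
Each element has $\kappa\theta$ entries in $D$, one per draw. Condition on the
entries that hold items of classes below $h$, and on the independent
randomness. This fixes the $F_i$. Call the remaining entries \emph{free}. The
free entries hold class-$h$ items independently, with probability at least
$x_{e,h}/4$ for an entry of $e$. Let $D'_h$ be a conditionally independent copy
of $D_h$. Let $\Pi$ be the set of elements occurring in $D_h$ or $D_h'$, and put
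$\nu=|D_h|+|D'_h|$. We first bound
\[
 \Delta=\max_{Z\subseteq E}\bigl(|D'_h\cap C(Z)|-\kappa|Z|\bigr).
\]
The empty set gives zero, so only sets with $|Z|\le\nu/\kappa$ matter.

\emph{Replacing $Z$ by elements of $\Pi$.}
Fix such a $Z$ and put $Q_0=E$. Let $Y_i$ be a basis over $Q_i$ of
$\Pi\cap Q_{i-1}\cap\cl(Q_i\cup Z)$. Then
$r(Z\mid Q_i)=|Y_i|+r(Z\mid Q_i\cup Y_i)\ge|Y_i|+r(Z\mid Q_{i-1})$, so
$\sum_i|Y_i|\le|Z|$. Define
\[
 C^*=\Pi\cap\bigcup_i\bigl(\cl(Q_i\cup Y_i)\setminus Q_i\bigr).
\]
If $e\in C(Z)$, the least $i$ with $e\notin Q_i$ satisfies
$e\in Q_{i-1}\cap\cl(Q_i\cup Z)$. Hence $\Pi\cap C(Z)\subseteq C^*$.
Lemma~\ref{lem:expansion}(a) gives $|D_h\cap C^*|\le\kappa|Z|$, and so
\begin{equation}\label{eq:cstar}
 |D'_h\cap C(Z)|-\kappa|Z|\le|D'_h\cap C^*|-|D_h\cap C^*|.
\end{equation}

\emph{Counting the sets $C^*$.}
Fix an enumeration $e_1,\ldots,e_n$ of $E$ in which every $F_i$ is a prefix.
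For $i=h,\ldots,1$, insert $\Sigma_i$ and then $Y_i$ after the prefix $F_i$,
following any earlier insertions. Scan this longer list greedily to obtain a
basis $B$ of $M$. The span after $\Sigma_i$ is $Q_i$, and the span after $Y_i$
is $\cl(Q_i\cup Y_i)$. Let $B(e)$ be the minimal subset of $B$ that spans $e$.
An element $e\in\Pi$ then lies in $C^*$ exactly when the last member of $B(e)$
to be picked was picked in some segment $Y_i$.

Let $I\subseteq\Pi$ consist of the members of $B$ picked in inserted segments,
so $|I|\le2\nu/\kappa$. We claim that $I$ alone determines $B$, because
$e_j\in B\setminus I$ if and only if
$e_j\notin\cl(I\cup\{e_1,\ldots,e_{j-1}\})$. Indeed, if $e_j$ is skipped at its
own position, then it lies in this closure. If it is picked there, then this
closure is contained in $\cl(B\setminus\{e_j\})$, which does not contain $e_j$.

Give $e_j\in B\setminus I$ the number $y_{e_j}=-2^{(n+1)j}$. There is room to
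give the members of $I$ signed powers of two so that $|y_b|$ strictly increases
in the order of picking. Use a positive sign exactly in the segments $Y_i$.
The last term of a sum then determines its sign, so
\[
 C^*=\Bigl\{e\in\Pi:\sum_{b\in B(e)}y_b>0\Bigr\}.
\]
For fixed $I$, these sums are fixed affine functions of $(y_b)_{b\in I}$.
Counting the choices of $I$ and applying~\ref{f:sign}, we see that $C^*$
belongs to a family $\mathcal S$ determined by $\Pi$ and $\nu$, with
\[
 |\mathcal S|\le\Bigl(\sum_{j\le2\nu/\kappa}\binom\nu j\Bigr)^2
 \le(\mathrm e\kappa/2)^{4\nu/\kappa}.
\]

\emph{Symmetrization.}
Exchanging a free entry between $D_h$ and $D'_h$ preserves their joint law and
leaves $\Pi$ and $\nu$ unchanged. By~\eqref{eq:cstar} and~\ref{f:massart},
\[
 \E\Delta\le\E\nu\cdot\sqrt{8\log(\mathrm e\kappa/2)/\kappa}
 =O(\kappa^{-1/3})\,\kappa\theta n_h.
\]
Call an element bad if fewer than half of its entries are free. By Hoeffding's
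inequality, this has probability at most $\mathrm e^{-\kappa\theta/8}$. Averaging
over $D'_h$ gives, simultaneously for all $Z$,
\[
 \frac{\kappa\theta}8\bigl(x_h(C(Z))-x_h(\text{bad elements})\bigr)-\kappa|Z|
 \le\E_{D'_h}\Delta.
\]
Substitute the given $Z$, take expectations, and divide by $\kappa\theta/8$.
\end{proof}

\subsection{Expanding all classes in turn}

Let $V$ be a set of items, with class-$h$ part $V_h$. Starting from a class
$i\ge1$, alternately expand and add the items of $V$. That is, for $h\ge i$
define
\[
 F_{i,i}(V)=\varnothing,\qquad Q_{i,h}(V)=\ex_h(F_{i,h}(V)),\qquad
 F_{i,h+1}(V)=\cl(Q_{i,h}(V)\cup V_h),
\]
and let $\Gamma_i(V)=\bigcup_{h\ge i}Q_{i,h}(V)$. These flats increase with $h$
and with $V$, and decrease with $i$. The flat $Q_{i,h}(V)$ depends on $V$ only
through its classes $i,\ldots,h-1$. Call an item $(e,h)$ \emph{redundant} if
$e\in Q_{i,h}(V)$. By induction on $h$, adding or removing any number of
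redundant items changes none of the flats with first index $i$.

A random sequence $V^1,V^2,\ldots$ of sets of items is \emph{nested} if
$F_{i+1,h}(V^{i+1})\subseteq F_{i,h}(V^i)$ whenever $i<h$. It is \emph{adapted}
if each $V^i_h$ is determined by the classes of $D$ up to $h$ and by common
randomness independent of $D$.

\begin{lemma}\label{lem:leak}
Let $(V^i)$ be nested and adapted, and let $V^*=\bigcup_iV^i$. Fix $h$ and a
random set $Z\subseteq E$. Let $C$ be the set of elements lying in
$\cl(\Gamma_i(V^i)\cup Z)\setminus Q_{i,h}(V^i)$ for some $i\le h$. Then
\[
 \E\,x_h(C)\le\frac8\theta\,\E\bigl(|Z|+|V^*_{\ge h}|\bigr)
 +2n_{>h}+O(\kappa^{-1/3})\,n_h.
\]
\end{lemma}

\begin{proof}
For each $h'>h$, apply Lemma~\ref{lem:expansion}(b) to the chain
$(F_{i,h'}(V^i))_{i\le h'}$. Let $\Sigma$ be the union of all these generators,
so $\E|\Sigma|\le\theta n_{>h}/4$. Induction over the classes gives
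$\Gamma_i(V^i)\subseteq\cl(Q_{i,h}(V^i)\cup V^*_{\ge h}\cup\Sigma)$ for all
$i\le h$. Now apply Lemma~\ref{lem:stable} to the chain
$(F_{i,h}(V^i))_{i\le h}$ and the set $Z\cup V^*_{\ge h}\cup\Sigma$.
\end{proof}

\section{Selecting almost all uncrowded items}\label{sec:sparse}

This section constructs the top plan. Given numbers $k_1$ and $\rho_1$, take
$k_1$ draws independent of $X$. An item $(e,w)$ of $X$ is \emph{crowded} if $e$
is spanned by the items of weight more than $w/\rho_1$ in these draws. An
uncrowded item may well be spanned by much lighter ones. We show that this can
be prevented at almost no cost.

\begin{proposition}[Almost lossless selection]\label{prop:sparse}
There are integers $k_1,\rho_1\le\exp(O(\delta^{-1}\log(1/\delta)))$ such that
the following holds for every loopless matroid and every normalized instance.
From $k_1$ draws one can compute a plan with
\[
 \E[\text{weight of the items of $X$ that are not forced}]
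 \le O(\delta)W+\E[\text{weight of the crowded items of $X$}].
\]
\end{proposition}

Section~\ref{sec:sparse-alg} gives the algorithm.
Section~\ref{sec:sparse-item} follows one item through it, and
Section~\ref{sec:sparse-proof} adds up the losses.

\subsection{The algorithm}\label{sec:sparse-alg}

The parameters are
\[
 J=\frac2{\delta^2},\quad m=\frac J{\delta^2},\quad R=\frac m\delta,\quad
 \gamma=\frac1{4(J+1)},\quad K=\frac{2RJ}{\gamma\delta},
\]
and we use the construction of Section~\ref{sec:stable} with
\[
 \Lambda=\frac J\delta,\qquad \rho=\rho_1=\Lambda^{1/\delta},\qquad
 \theta=\frac{8(K+R)J\rho}\delta,\qquad
 \kappa=\Bigl(\frac{J\rho}\delta\Bigr)^3.
\]
The number of draws is $k_1=\kappa\theta+(J+1)K+R$.

\emph{Guards.}
Take \emph{groups} $j=0,\ldots,J$ of $K$ draws each, and keep each of their
items independently with probability $\gamma$. A \emph{slot} is a pair $(e,s)$
with $s\in[K]$. A \emph{cell} is a triple $(e,s,h)$; it belongs to the slot
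$(e,s)$ and to the item $(e,h)$. We represent the kept items by independent bits
$\xi^j(e,s,h)$ with means
\[
 \frac{\gamma x_{e,h}}{1-\gamma\sum_{h'<h}x_{e,h'}}\in
 [\gamma x_{e,h},\,2\gamma x_{e,h}].
\]
The least $h$ with $\xi^j(e,s,h)=1$ has exactly the law of the class of the kept
item on $e$ in draw $s$ of group $j$, and we identify the two. All means are at
most $1/2$.

\emph{Peeling.}
At first all pairs $(e,h)$, whether sampled or not, and all cells are
\emph{live}. In round $i=1,2,\ldots$, let $G^j_i$ be the set of items that have
a live cell with $\xi^j=1$. A live item $(e,h)$ stays live if $h>i$ and
$e\in Q_{i,h}(G^0_i)$. Otherwise it \emph{leaves}, and its \emph{layer} is $i$.
We reveal the bits of all groups on the live cells of the leaving items. At the
end of the round these cells die, and so does every cell of a slot in which a
one was revealed.

The algorithm sees only the first one in each slot and group, and this is
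enough. Since $Q_{i,h}$ increases with $h$, the items on an element leave in
order of increasing class. So no one is revealed in an earlier round than the
first one of its slot and group. Until the slot dies, that first one is live
and makes the later ones redundant. The computation is also finite: once $i$
exceeds every sampled class, all the flats are empty and all items leave.

\begin{algorithm}[htbp]
\caption{A plan for the uncrowded items}\label{alg:sparse}
\DontPrintSemicolon
Choose the classes and expansions, draw the guards, and run the peeling\;
Let the \emph{boundaries} be $1$ and the integers $c\ge2$ in a uniformly random residue class modulo $m$. Consecutive boundaries $c<c'$ define a \emph{block} $[c,c')$ of layers\;
Set $O_1\gets E$, and $O_c\gets\bigcap_{j=1}^J\Gamma_c(G^j_c)$ for every boundary $c>1$\;
Call an item $(e,h)$ of layer $a\in[c,c')$ \emph{admissible} if (i) it has at least $K/2$ live cells in round $a$, and (ii) $c=1$ or $e\in Q_{c,h}(G^j_c)$ for all $j=1,\ldots,J$\;
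Take fresh draws $Y_1,\ldots,Y_R$ and a uniform $\sigma\in\{0,\ldots,R-1\}$\;
\ForEach{block $[c,c')$ and $b\in[c,c')$}{
 $\Phi_b\gets\cl\bigl(O_{c'}\cup\{\text{admissible items of }Y_1\cup\cdots\cup Y_\sigma\text{ with layer in }[b,c')\}\bigr)$\;
}
Let $\Omega$ consist of the admissible items $(e,h)$ with $e\notin\Phi_a$, where $a$ is the layer of the item\;
\Return{the chain matroid of all the flats $O_c$ and $\Phi_b$, together with $\Omega$}
\end{algorithm}

We have $O_{c'}\subseteq O_c$, and the admissible items of the block $[c,c')$
lie in $O_c$. The flats therefore form a chain:
\begin{equation}\label{eq:chain}
 \cdots\supseteq O_c\supseteq\Phi_c\supseteq\Phi_{c+1}\supseteq\cdots
 \supseteq\Phi_{c'-1}\supseteq O_{c'}\supseteq\cdots.
\end{equation}

\subsection{The fate of one item}\label{sec:sparse-item}

Condition on the classes and on $D$. Fix an item $g=(e,h)$ with
$e\notin\ex_h(\varnothing)$. Let $a\le h$ be its layer and $[c,c')$ its block.
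The bits of classes below $h$ determine which cells of classes up to $h$ are
live in each round. In this subsection we may therefore ignore all other bits,
and only finitely many remain. Let $\mathcal H_i$ record the bits revealed
before round $i$.

Round $i$ can be carried out one class at a time, from light to heavy. Items
that stay live are redundant for $G^0_i$. So the bits of group $0$ already
revealed determine which items of the next class leave. Every bit is thus
selected for revelation on the basis of bits revealed earlier. Consequently,
\begin{equation}\label{eq:fresh}
 \text{given $\mathcal H_i$, the bits on live cells are independent and have
 their original means.}
\end{equation}
For $i\le h$, let $U^j_i$ be the event $e\notin Q_{i,h}(G^j_i)$.
By~\eqref{eq:fresh}, the probability $p_i=\Pr(U^j_i\mid\mathcal H_i)$ is the same
for all groups, and it is a decreasing function of the set of live cells. We
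have $U^j_i\subseteq U^j_{i+1}$ and $p_1\le\cdots\le p_h=1$. The layer $a$ is the
first round in which $U^0_i$ occurs.

The first lemma says that many unlikely chances to leave do not add up. A
statement of this kind is obtained in~\cite{openai} from disjoint certificates.
A stopping argument gives the form we need.

\begin{lemma}\label{lem:exit}
$\Pr(p_a<\delta)\le2\delta$.
\end{lemma}

\begin{proof}
In round $i$, reveal the bits of group $0$ first, one at a time. Track the
conditional probability $z$ of $U^0_i$. It starts at $p_i$ and ends at $0$ or
$1$. It at most doubles in one step, since revealing a one cannot increase it
and a zero has probability at least $1/2$.

For $i<h$, every value of $z$ during round $i$ is at most $p_{i+1}$. Indeed,
$z$ is the probability that $e\notin Q_{i,h}(\cdot)$ for the ones revealed so far
in the round together with fresh bits on all other live cells. The probability
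$p_{i+1}$ uses fresh bits on a subset of those other cells, and the smaller
operator $Q_{i+1,h}$.

Consider the first moment, over all rounds, at which $z\ge\delta$. If
$p_a<\delta$, this moment occurs during round $a$ and after its start, so
$z<2\delta$ there. Given any such moment with $z<2\delta$, the event $U^0_i$ of
the current round has probability less than $2\delta$.
\end{proof}

\begin{lemma}\label{lem:admissible}
The item $g$ is admissible with probability at least $1-3\delta$.
\end{lemma}

\begin{proof}
A slot contains a one in some group with probability at most $1/4$,
independently across slots. So condition (i) fails with probability at most
$\mathrm e^{-K/8}\le\delta$.

For (ii), let $\eta=\delta/J$, and let $i_0$ be the first round with
$p_{i_0}\ge\eta$. From then on, $g$ leaves in each round with probability at
least $\eta$, so $\E(a-i_0+1)_+\le1/\eta$. The boundaries are independent of the
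peeling. Hence a boundary other than $1$ lies in $[i_0,a]$ with probability at
most $1/(\eta m)=\delta$.

Otherwise $c=1$ or $c<i_0$. Then (ii) can fail only if $i_0>1$ and
$U^j_{i_0-1}$ occurs for some $j\ge1$. Fix $j\ge1$ and $i<h$. Condition on
$\mathcal H_i$ and on all groups other than $j$. This determines the items that
leave in round $i$. The event $U^j_i$ is decreasing in $\xi^j$ and has
probability $p_i$. The event $p_{i+1}\ge\eta$ is increasing in $\xi^j$, since
additional ones only kill additional slots. By~\ref{f:harris},
\[
 \Pr(i_0>1\text{ and }U^j_{i_0-1})
 \le\sum_{i<h}\E\bigl[\ind\{p_i<\eta\}\,p_i\,
 \Pr(p_{i+1}\ge\eta\mid\mathcal H_i)\bigr]\le\eta.
\]
A union bound over $j$ adds $J\eta=\delta$.
\end{proof}

We next show that the deeper flats rarely swallow $g$. For $j\ge1$ and any
layer $b$, let $b^+$ be the least boundary greater than $b$, and put
\begin{equation}\label{eq:hybrid}
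 V^{j,b}=G^j_{b^+}\cup\{\text{admissible items of }Y_1\cup\cdots\cup Y_R
 \text{ with layer in }[b,b^+)\}.
\end{equation}
The class of an item is at least its layer, and
$O_{b^+}\subseteq\Gamma_{b^+}(G^j_{b^+})$. Therefore
\begin{equation}\label{eq:every-group}
 \Phi_b\subseteq\Gamma_b(V^{j,b})\qquad\text{for every }j=1,\ldots,J.
\end{equation}
This is the purpose of the intersection defining $O_{b^+}$: one favorable group
will be enough.

\begin{lemma}\label{lem:favorable}
With probability at least $1-4\delta$, some $j\ge1$ satisfies
$e\notin Q_{a,h}(V^{j,a})$.
\end{lemma}

\begin{proof}
Fix the boundaries. Then $c'=a^+$ is a stopping time, and we condition on
$\mathcal H_{c'}$. By Lemma~\ref{lem:exit}, we may assume $p_a\ge\delta$ at a
cost of $2\delta$. Generate new bits, with the original means, on the cells
that are live in round $a$ but not in round $c'$. Let $G'$ be the set of items
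that receive a one. By~\eqref{eq:fresh}, each $G'\cup G^j_{c'}$ is generated by
fresh bits on exactly the cells that were live in round $a$. Hence the
variables
\[
 q_j=\Pr_{G'}\bigl(e\notin Q_{a,h}(G'\cup G^j_{c'})\bigr),\qquad j=1,\ldots,J,
\]
are independent and have mean $p_a\ge\delta$. Each is at least $\delta/2$ with
probability at least $\delta/2$. So, except with probability
$(1-\delta/2)^J\le\delta$, some $j$ has $q_j\ge\delta/2$. Condition on the guards
and fix such a $j$.

Let $A$ be the set of items of class below $h$ that have layer in $[a,c')$ and
at least $K/2$ live cells in round $a$. It contains every admissible item of
these classes and layers. The set $G'$ contains the items $(f,h')\in A$
independently, each with probability at least
\[
 1-\exp(-K\gamma x_{f,h'}/2)=1-\exp(-RJ\,x_{f,h'}/\delta).
\]
Thus, on $A$, it can be coupled to contain $RJ$ independent Poisson processes
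with intensities $x_{f,h'}/\delta$. Each such process can be coupled to contain
a draw. Indeed, if $s=\sum_{h'}x_{f,h'}\le1-\delta$, then the process has a point
on $f$ with probability $1-\mathrm e^{-s/\delta}\ge s/(s+\delta)\ge s$, and a
uniformly chosen point on $f$ has the correct class distribution.

It follows that $G'$ can be coupled to contain $J$ independent copies of
$Y\cap A$, where $Y=Y_1\cup\cdots\cup Y_R$. Let $z$ be the probability over $Y$
that $e\notin Q_{a,h}((Y\cap A)\cup G^j_{c'})$. Monotonicity gives
$\delta/2\le q_j\le z^J$, so $z\ge1-\log(2/\delta)/J\ge1-\delta$. Finally, the
items of $V^{j,a}$ of class below $h$ all lie in $(Y\cap A)\cup G^j_{c'}$.
\end{proof}

\subsection{The guarantee}\label{sec:sparse-proof}

\begin{lemma}\label{lem:blocked}
Conditional on $g\in X$, the probability that an item $g$ lies in $\Omega$ but
is not forced is at most $\delta$.
\end{lemma}

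\begin{proof}
Condition on everything except $Y_1,\ldots,Y_R$, $\sigma$, and $X$. This fixes
the layers and the admissible items. Let $g=(e,h)$ have layer $a\in[c,c')$. If
$g\in\Omega$, then $e\in O_c\setminus\Phi_a$. So $e$ lies in the part
of~\eqref{eq:chain} immediately outside $\Phi_b$, where $b\in[c,a]$ is the least
index with $e\notin\Phi_b$.

Consider another item of $\Omega$ in this part. Its element lies in
$O_c\setminus O_{c'}$, so its block is also $[c,c')$. If $b>c$, its element lies
in $\Phi_{b-1}$, so its layer is at least $b$. Thus, if $g$ is not forced, then
\[
 e\in\cl\bigl(\Phi_b\cup\{\text{admissible items of }X\setminus\{g\}
 \text{ with layer in }[b,c')\}\bigr)\setminus\Phi_b.
\]
For a fixed $b$, replacing $X\setminus\{g\}$ by $Y_{\sigma+1}$ can only increase
the probability of this event. The event then says that $e$ enters $\Phi_b$
exactly when $\sigma$ is increased by one. For fixed $Y_1,\ldots,Y_R$, this holds
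for at most one value of $\sigma$. Summing over the at most $m$ choices of $b$
gives $m/R=\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sparse}]
Items in no class account for expected weight $\delta W$. If $(e,w)$ has class
$h$ and $e\in\ex_h(\varnothing)\subseteq\cl(D_h)$, then $e$ is spanned by items
of weight more than $w/\rho_1$ from at most $k_1$ draws. Such items account for
at most the expected crowded weight.

Consider any other item $(e,h)$ of $X$, with layer $a$. By
Lemmas~\ref{lem:admissible}--\ref{lem:blocked}, except with probability
$8\delta$, either it is forced, or $e\in\Phi_a\setminus Q_{a,h}(V^{j,a})$ for
some $j\ge1$. In the latter case~\eqref{eq:every-group} gives
\begin{equation}\label{eq:leak}
 e\in\Gamma_a(V^{j,a})\setminus Q_{a,h}(V^{j,a}).
\end{equation}

We bound this case by applying Lemma~\ref{lem:leak} to $(V^{j,b})_{b\ge1}$ for
each $j$. The sequence is adapted, since the live cells, layers, and
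admissibility in class $h$ depend on $D$ only through its classes up to $h$. It
is also nested. Within a block, the sets $V^{j,b}$ decrease with $b$. At a
boundary $c>1$, condition (ii) says that the admissible items of the block
starting at $c$ are redundant for $G^j_c$. Since $G^j_{c^+}\subseteq G^j_c$ and
$G^j_c\subseteq V^{j,c-1}$, we get
\[
 F_{c,h}(V^{j,c})\subseteq F_{c,h}(G^j_c)\subseteq F_{c-1,h}(V^{j,c-1})
 \qquad(h\ge c).
\]
All the sets lie in $G^j_1\cup Y_1\cup\cdots\cup Y_R$, so
$\E|V^*_{\ge h}|\le(K+R)n_{\ge h}$. By Lemma~\ref{lem:leak} with
$Z=\varnothing$, the items of $X$ satisfying~\eqref{eq:leak} have expected
weight at most
\[
 J\sum_h\tau_h\Bigl(\frac{8(K+R)}\theta\,n_{\ge h}+2n_{>h}
 +O(\kappa^{-1/3})\,n_h\Bigr).
\]
This is $O(\delta)W$ by~\eqref{eq:classes} and the choice of $\Lambda$,
$\theta$, and $\kappa$.
\end{proof}

\section{A tight guarantee from constantly many samples}\label{sec:main}

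It remains to choose the chain on which the walk runs. We need short ladders, a
negligible $\Floor$, and few crowded high items.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k_1,\rho_1$ be as in Proposition~\ref{prop:sparse}. Use the construction
of Section~\ref{sec:stable} with new draws and the new parameters
\[
 \theta=\frac{k_1\rho_1}\delta,\qquad\Lambda=\frac\theta\delta,\qquad
 \rho=\Lambda^{1/\delta},\qquad\kappa=\Bigl(\frac\rho\delta\Bigr)^3.
\]
Discard the items in no class, at an expected cost of $\delta W$. Put $P_0=E$
and $P_i=\Gamma_i(\varnothing)$ for $i\ge1$. These flats decrease and are
eventually empty. Run Algorithm~\ref{alg:walk} on this chain with the scales
$\tau_i$. For the top plan, apply Proposition~\ref{prop:sparse} to $\Ntop$ and
the instance of high items on $\Etop$, using $k_1$ further draws. This instance
has mass at most $W$.

\emph{The bottom of the ladders.}
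By Lemma~\ref{lem:expansion}(b), the generators of the classes $h\ge i$ span
$P_i$. So $\E\,r(N_i)\le\theta n_{\ge i}/4$, and~\eqref{eq:classes} gives
\[
 \E\Floor\le\frac\theta4\sum_{i\ge1}\tau_{i-1}n_{>i-1}
 \le\frac{\theta W}{2\Lambda}\le\delta W.
\]

\emph{The top of the ladders.}
By Proposition~\ref{prop:sparse}, $\E\Loss$ is at most $O(\delta)W$ plus the
expected weight of the high items that are crowded in $\Ntop$. Take $k_1$ fresh
draws, and let $Z_y$ be the set of elements of their items of weight more than
$y/\rho_1$. Then
\[
 \int_0^\infty\E|Z_y|\,dy\le k_1\rho_1W.
\]
Let $(e,w)$ be a high item of class $h$ that these draws crowd in $\Ntop$, and
let $e$ be in $N_i$. Since the item is high, $i+1\le h$. Since $\Ntop$ is a
restriction of $\bigoplus_iN_i$, for every $y<w$ we have
\[
 e\in\cl(P_{i+1}\cup Z_y)\setminus P_{i+1}
 \subseteq\cl(\Gamma_{i+1}(\varnothing)\cup Z_y)\setminus Q_{i+1,h}(\varnothing).
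\]
Also $w\le2(w-\tau_{h-1})=2\int_{\tau_{h-1}}^{\tau_h}\ind\{y<w\}\,dy$. The
sequence of empty sets is nested and adapted. So Lemma~\ref{lem:leak}
and~\eqref{eq:classes} bound the expected crowded weight by
\[
 2\sum_h\int_{\tau_{h-1}}^{\tau_h}
 \Bigl(\frac{8\,\E|Z_y|}\theta+2n_{>h}+O(\kappa^{-1/3})n_h\Bigr)dy
 \le\Bigl(\frac{16k_1\rho_1}\theta+\frac8\Lambda+O(\kappa^{-1/3})\rho\Bigr)W
 =O(\delta)W.
\]
Proposition~\ref{prop:walk} now gives~\eqref{eq:goal}, and
Lemma~\ref{lem:normalize} gives the ratio $1/2-O(\varepsilon)$.

\emph{Samples and running time.}
The number of draws is
$\kappa\theta+T+k_1=\exp(O(\delta^{-2}\log(1/\delta)))$. With
$\delta=\varepsilon^3$, this is the bound stated in the theorem. The numbers of
relevant classes and peeling rounds are at most linear in the logarithm of the
ratio between the largest sampled weight and $w_0$, plus a constant. Each
expansion is a submodular minimization, and the other steps compute closures
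and intersections. For fixed $\varepsilon$, the running time is therefore
polynomial.
\end{proof}

\end{document}
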